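\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\alg}{\mathsf{ALG}}
\newcommand{\val}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\Match}{\mathcal{M}}

\title{The Power of Randomization in Online Hypergraph Matching\\ Is Polynomially Small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For online integral matching on $k$-uniform hypergraphs, the greedy algorithm is $1/k$-competitive, and it is known that no randomized algorithm is $2/k$-competitive. We show that the optimal ratio under vertex arrivals is $(1+k^{-\Theta(1)})/k$.

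The main contribution is an explicit instance of polynomial size on which, for large $k$, no randomized algorithm is $1/(k-k^{5/6})$-competitive. The same construction rules out the ratio $1/(k-k^{7/8})$ for algorithms that may discard hyperedges for free. It is built from affine subspaces over $\F_2$ whose intersections carry out an equality test, which lets the same vertices hide the optimum at two scales.

In the other direction, we prove that for every $k\geq 3$ there exists a randomized algorithm with ratio $1/(k-\Omega(1/\log k))$. Thus the polynomial form of the error term cannot be improved.
\end{abstract}

\section{Introduction}
In the online bipartite matching problem of Karp, Vazirani and Vazirani~\cite{KVV}, the vertices on one side of a graph arrive one by one, and each must be matched or rejected on arrival. The greedy algorithm is $1/2$-competitive, which is optimal for deterministic algorithms. Randomization raises the ratio to $1-1/e$, and even fractional algorithms can do no better. This paper asks how much of this advantage remains when a request needs several resources at once.

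\subsection{Online hypergraph matching}
In the $k$-uniform version of the problem, every hyperedge consists of one online node and $k-1$ offline nodes. An online node arrives together with its hyperedges, and the algorithm may add one of them to its matching. We write $\rho_k$ for the optimal competitive ratio of a randomized integral algorithm.

The fractional problem is well understood. Its optimal ratio is $(1\pm o(1))/\ln k$ for large $k$~\cite{BN,TU}, and Borst, Kashaev and Koh~\cite{BKK} showed that it is exactly $(e-1)/(e+1)$ for $k=3$. For the integral problem, greedy gives $\rho_k\geq 1/k$. Tr\"obst and Udwani~\cite{TU} proved that $\rho_k\leq(2+o(1))/k$, and this was sharpened to $(2-2^{1-k})/k$ in~\cite{BKK}. These bounds allow randomization to double the guarantee of greedy, and they also allow it to be useless for all $k\geq 3$.

Borst et al.~\cite{BKK} ask for the optimal integral ratio as a function of $k$, whether greedy can be beaten for $k=3$, and what happens if hyperedges may be removed from the matching. We refer to this last variant as \emph{free disposal}.

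\subsection{Our contributions}
Our main result removes the factor $2$, with an error term that is polynomially small.

\begin{theorem}\label{thm:upper}
Let $k$ be sufficiently large. For online integral matching on $k$-uniform hypergraphs:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item no randomized algorithm is $1/(k-k^{5/6})$-competitive;
\item no randomized algorithm with free disposal is $1/(k-k^{7/8})$-competitive.
\end{enumerate}
Both statements hold under vertex arrivals and under edge arrivals, already on $k$-partite hypergraphs with $k^{O(1)}$ hyperedges.
\end{theorem}

The instance has a matching of size almost $k$, yet an online algorithm collects only $1+k^{-\Omega(1)}$ hyperedges in expectation. As in~\cite{TU,BKK}, optimal hyperedges are hidden among decoys that intersect everything arriving later. The earlier instances have one decoy per optimal hyperedge, and we need polynomially many. There is almost no room for them, since an early decoy has only about one vertex to spend on each later optimal hyperedge. We meet this requirement with an algebraic set system (Lemma~\ref{lem:design}).

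Our second result shows that some error term is necessary.

\begin{theorem}\label{thm:lower}
For every $k\geq3$, there exists a randomized integral algorithm for $k$-uniform hypergraphs under vertex arrivals with competitive ratio at least
\[
\Big(k-\frac{1}{1536(\ln k+2)}\Big)^{-1}.
\]
\end{theorem}

In particular $\rho_3>1/3$. The margin is very small, and the algorithm comes from the minimax theorem, so we make no claim about its running time. Together, the two theorems place the relative advantage $k\rho_k-1$ over greedy between $\Omega(1/(k\log k))$ and $O(k^{-1/6})$.

\begin{corollary}
Under vertex arrivals, with or without free disposal, the optimal competitive ratio for integral matching on $k$-uniform hypergraphs is $(1+k^{-\Theta(1)})/k$.
\end{corollary}

\subsection{Related work}
On graphs under edge arrivals, greedy is optimal by a result of Gamlath et al.~\cite{GKMSW}. Assadi, Jiang and Xiang~\cite{AJX} extended this to free disposal. For large $k$ and free disposal, upper bounds of $O(\log k/k)$ were proved for $k$-sparse packing constraints~\cite{CJTW} and for intersections of $k$ matroids~\cite{FNSZ}. Ratios of order $1/k$ are known for weighted hypergraph matching under random-order and stochastic arrivals~\cite{KRTV,MRST,MSV}.

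In the offline setting, the standard LP has integrality gap $k-1+1/k$ when a projective plane of order $k-1$ exists~\cite{CL}. This does not bound $\rho_k$, because integral algorithms are compared with the integral optimum. Indeed, Hajiaghayi and Mittal~\cite{HM} show that a $(4-o(1))/k$ fraction of the optimum can be found offline in polynomial time. Their matching hardness result also uses linear maps over finite fields to encode the disagreement of two labels by a shared vertex.

Several of our tools come from elsewhere. Passing to a known prior by minimax, and then following the posterior of the offline optimum, is the method of Kesselheim, Molinaro, Patton and Singla~\cite{KMPS}. Nested copies of a hard instance were used for online lower bounds by Bartal, Fiat and Leonardi~\cite{BFL}. The encoding of a branching program by intersections of subspaces is due to Pudl\'ak and R\"odl~\cite{PR}. Our set system also uses a quotient of a spread by one vector, as in the construction of dual hyperovals by Dempwolff and Kantor~\cite{DK}.

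\subsection{Paper organization}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:alg} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. These two sections can be read independently. Section~\ref{sec:conc} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
An instance is a finite $k$-uniform hypergraph $\Hyp=(V,W,H)$ with offline nodes $V$ and a sequence $W=(w_1,w_2,\dots)$ of online nodes. Each hyperedge contains exactly one online node. At time $t$ the set $\delta(w_t)$ of hyperedges containing $w_t$ is revealed, and the algorithm may add one of them to its matching. We write $\Hyp_t$ for everything revealed up to and including time $t$. With free disposal, the algorithm may also delete hyperedges from its matching at any time, but it can never recover a rejected or deleted hyperedge. Under \emph{edge arrivals}, all $k$ nodes of a hyperedge are offline, and hyperedges arrive one at a time.

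Let $\opt(\Hyp)$ be the maximum size of a matching, and let $\val(\mathcal A,\Hyp)$ be the size of the final matching of an algorithm $\mathcal A$. A randomized algorithm is \emph{$\rho$-competitive} if $\E[\val(\mathcal A,\Hyp)]\geq\rho\,\opt(\Hyp)$ for every fixed $\Hyp$.

We use both directions of Yao's principle~\cite{Yao}. The standard proof is recalled in Appendix~\ref{app:yao}.

\begin{lemma}\label{lem:yao}
A $\rho$-competitive randomized algorithm exists if and only if, for every finitely supported distribution over instances, some online algorithm $\mathcal A$ satisfies $\E[\val(\mathcal A,\Hyp)]\geq\rho\,\E[\opt(\Hyp)]$. This $\mathcal A$ may depend on the distribution and can be taken to be deterministic.
\end{lemma}

To handle every large $k$, we need a result on gaps between primes.

\begin{theorem}[Baker, Harman and Pintz~\cite{BHP}]\label{thm:primes}
For all sufficiently large $x$, the interval $[x-x^{0.525},x]$ contains a prime.
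\end{theorem}

\section{An integral algorithm better than greedy}\label{sec:alg}
In this section we prove Theorem~\ref{thm:lower}. Let $d:=k-1\geq2$. By Lemma~\ref{lem:yao}, we may assume that $\Hyp$ is drawn from a known, finitely supported distribution. Fix a maximum matching $O=O(\Hyp)$ of every instance, and define the posterior
\[
\pi_t(e):=\Pr[e\in O\mid\Hyp_t]\qquad(e\in\delta(w_t)).
\]
Note that $P_t:=\sum_e\pi_t(e)\leq1$. A hyperedge is \emph{free} if it is disjoint from the current matching.

\begin{algorithm}[h]
\caption{Sampling from the posterior}\label{alg:main}
\begin{algorithmic}
\State \textbf{when $w_t$ arrives:}
\State\quad let $a_t$ be the sum of $\pi_t(e)$ over the free hyperedges $e\in\delta(w_t)$
\State\quad let $\kappa_t:=\min(2,1/a_t)$, where $\kappa_t:=2$ if $a_t=0$
\State\quad pick at most one hyperedge, choosing each free $e$ with probability $\kappa_t\pi_t(e)$
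\end{algorithmic}
\end{algorithm}

We have $1\leq\kappa_t\leq2$, and the algorithm makes a pick at time $t$ with probability $m_t:=\kappa_ta_t=\min(2a_t,1)$. Write
\[
\alg:=\E\sum_tm_t\qquad\text{and}\qquad\opt:=\E|O|=\E\sum_tP_t .
\]
The random choices of the algorithm are independent of $\Hyp$. Hence $\pi_t(e)$ is still the probability that $e\in O$ if we also condition on the picks made before time $t$.

\subsection{The slack in the greedy analysis}
Let $O_t$ be the set of hyperedges of $O$ arriving after time $t$. At time $t$, all sums over $r$ range over $O_t$. Let $Y_t(r)\in\{0,1\}$ indicate that $r$ meets a hyperedge picked before time $t$, and let
\[
h_t(r):=\kappa_t\sum_{e\text{ free},\ e\cap r\neq\emptyset}\pi_t(e)
\]
be the probability that the pick at time $t$ meets $r$. A hyperedge in $\delta(w_t)$ meets at most $d$ members of $O_t$, so $\sum_rh_t(r)\leq dm_t$.

The expected number of hyperedges of $O$ that are free on arrival is $\E\sum_ta_t$. The expected number of the others is
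\[
K:=\E\sum_t\sum_rh_t(r)\big(1-Y_t(r)\big).
\]
Therefore $\opt=\E\sum_ta_t+K$. It follows that the slack $D:=k\,\alg-\opt$ is a sum of three nonnegative terms:
\begin{equation}\label{eq:slack}
D=\underbrace{\E\sum_t(m_t-a_t)}_{D_1}
+\underbrace{\E\sum_t\Big(dm_t-\sum_rh_t(r)\Big)}_{D_2}
+\underbrace{\E\sum_t\sum_rh_t(r)Y_t(r)}_{D_3}.
\end{equation}
In particular $\opt\leq k\,\alg$. We set
\[
\varepsilon:=\frac1{256(\ln k+2)}
\]
and will show that $D\geq\varepsilon\,\alg/6$.

The idea is as follows. If $D_2$ is small, then optimal hyperedges are blocked through many small risks. At a typical pick, many of the optimal hyperedges that it might meet have then already been at risk, so a constant fraction of them is already blocked. This makes $D_1$ or $D_3$ large.

\begin{lemma}\label{lem:small}
$\E\sum_t\sum_rh_t(r)^2\leq2dD_2$.
\end{lemma}
\begin{proof}
For an offline node $v$, let $\nu_t(v):=\kappa_t\sum_{e\text{ free},\,e\ni v}\pi_t(e)$. Let $o_t$ be the set of offline nodes of the hyperedge of $O$ at $w_t$, with $o_t=\emptyset$ if there is none. A hyperedge $e\in\delta(w_t)$ meets at most $d-|e\cap o_t|$ members of $O_t$. Hence
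\[
dm_t-\sum_rh_t(r)\geq\sum_{v\in o_t}\nu_t(v).
\]
Given $\Hyp_t$ and the earlier picks, $v\in o_t$ has probability $\sum_{e\ni v}\pi_t(e)\geq\nu_t(v)/2$. So $D_2\geq\frac12\E\sum_t\sum_v\nu_t(v)^2$.

On the other hand, $h_t(r)\leq\sum_{v\in r\cap V}\nu_t(v)$. By Cauchy--Schwarz and the disjointness of the members of $O_t$, we get $\sum_rh_t(r)^2\leq d\sum_v\nu_t(v)^2$.
\end{proof}

\subsection{Concentration of the blocked hyperedges}
Call a time $t$ \emph{full} if $a_t\geq1-\varepsilon$. At such a time $m_t=1$. For $r\in O_t$, define
\[
\Lambda_t(r):=\sum_{s<t}h_s(r)\big(1-Y_s(r)\big),\qquad
g_t(r):=\sum_{e\cap r\neq\emptyset}\pi_t(e),\qquad
\bar g_t(r):=g_t(r)\cdot\mathbf 1[g_t(r)\leq2\varepsilon].
\]
Unlike $h_t$, the weights $g_t$ do not depend on the picks. If $z_t(r)$ is the part of $g_t(r)$ that comes from hyperedges which are not free, then
\begin{equation}\label{eq:compare}
\tfrac12h_t(r)\leq g_t(r)\leq h_t(r)+z_t(r),\qquad z_t(r)\leq1-a_t,\qquad\sum_rz_t(r)\leq d(1-a_t).
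\end{equation}

\begin{lemma}\label{lem:conc}
$\displaystyle\E\sum_{t\text{ full}}\sum_r\bar g_t(r)\Lambda_t(r)\leq2dD+\frac{d}{64}\,\alg$.
\end{lemma}
\begin{proof}
Let $A_t:=\sum_r\bar g_t(r)\Lambda_t(r)$, $X_t:=\sum_r\bar g_t(r)Y_t(r)$ and $b:=2\varepsilon d$. Fix $\Hyp$ and $t$, so that the weights $\bar g_t(r)$ are constants. Then $X_t=\sum_{s<t}\Delta_s$, where
\[
\Delta_s:=\sum_{r\in O_t}\bar g_t(r)\big(Y_{s+1}(r)-Y_s(r)\big)\in[0,b].
\]
Let $\bar\Delta_s$ be the expectation of $\Delta_s$ given the picks before time $s$. Then $A_t=\sum_{s<t}\bar\Delta_s$. Since $\exp(-u)\leq1-u/2$ on $[0,1]$, the conditional expectation of $\exp(-\Delta_s/b)$ is at most $\exp(-\bar\Delta_s/(2b))$. Applying this for $s=t-1,\dots,1$ gives
\begin{equation}\label{eq:mgf}
\E[\exp(Z_t)\mid\Hyp]\leq1,\qquad\text{where }Z_t:=\frac{A_t-2X_t}{2b}.
\end{equation}
The inequality $u\leq\exp(u)$ with $u=Z_t-\ln k$ yields
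\begin{equation}\label{eq:At}
A_t\leq2X_t+2b\ln k+\frac{2b}{k}\exp(Z_t).
\end{equation}

We sum the three terms over the full times. By~\eqref{eq:compare}, a full time satisfies $X_t\leq\sum_rh_t(r)Y_t(r)+d(m_t-a_t)$. So $\E\sum_{t\text{ full}}X_t\leq D_3+dD_1\leq dD$. The expected number of full times is at most $\alg$. Finally, a full time has $P_t\geq1/2$, and this condition depends only on $\Hyp$. Hence~\eqref{eq:mgf} gives
\[
\E\sum_{t\text{ full}}\exp(Z_t)\leq\E\,\big|\{t:P_t\geq1/2\}\big|\leq2\,\opt\leq2k\,\alg.
\]
By~\eqref{eq:At}, $\E\sum_{t\text{ full}}A_t\leq2dD+2b(\ln k+2)\,\alg$, and $2b(\ln k+2)=d/64$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Every term $h_t(r)(1-Y_t(r))$ of $K$ belongs to at least one of the following classes.
\begin{enumerate}
\item \emph{$t$ is not full.} Then $m_t-a_t=\min(a_t,1-a_t)\geq\varepsilon m_t$. These terms contribute at most $dD_1/\varepsilon$.
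\item \emph{$h_t(r)>\varepsilon$.} By Lemma~\ref{lem:small}, these terms contribute at most $2dD_2/\varepsilon$.
\item \emph{$h_t(r)\leq\varepsilon$ and $\Lambda_t(r)\leq1/8$.} For fixed $r$, these terms are increments of the nondecreasing sequence $\Lambda_t(r)$, each ending at a value of at most $1/8+\varepsilon$. As $\opt\leq k\,\alg\leq\frac32d\,\alg$, they contribute at most $(1/8+\varepsilon)\,\opt\leq d\,\alg/4$.
\item \emph{$t$ is full, $h_t(r)\leq\varepsilon$ and $\Lambda_t(r)>1/8$.} By~\eqref{eq:compare} we have $g_t(r)\leq2\varepsilon$, so $h_t(r)\leq2\bar g_t(r)\leq16\,\bar g_t(r)\Lambda_t(r)$. By Lemma~\ref{lem:conc}, these terms contribute at most $32dD+d\,\alg/4$.
\end{enumerate}
Since $K\geq\opt-\alg=d\,\alg-D$, we obtain
\[
d\,\alg-D\leq\frac{2dD}{\varepsilon}+32dD+\frac d2\,\alg.
\]
Thus $\alg/2\leq(2/\varepsilon+33)D\leq3D/\varepsilon$. This says that $\opt\leq(k-\varepsilon/6)\,\alg$, and Lemma~\ref{lem:yao} completes the proof.
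\end{proof}

\section{Upper bound with a polynomially small error}\label{sec:upper}
We now prove Theorem~\ref{thm:upper}. For a prime $p$, a \emph{plane of order $p$} is a copy of $\F_p^2$. Its \emph{line} with slope $s$ and intercept $j$ is $\{(X,sX+j):X\in\F_p\}$. Lines with different slopes intersect, and distinct lines with the same slope are disjoint.

\subsection{Overview of the construction}
\paragraph{Two candidates.}
The instances of~\cite{TU,BKK} have about $k$ phases with two hyperedges each. One of the two, chosen at random, belongs to the optimum, and the other meets all later hyperedges. An algorithm survives each pick with probability $1/2$, so it collects about two hyperedges. We need to lower this probability to $k^{-\Omega(1)}$ while keeping the optimum close to $k$.

\paragraph{Many candidates at twice the size.}
Consider two blocks of hyperedges that share a plane of order $p$. For each of $L$ slopes, the first block offers the lines with intercepts $1,\dots,(p-1)/2$. One slope is then chosen at random, and the second block offers the lines of this slope with intercepts $-1,\dots,-(p-1)/2$. A line of the first block with a wrong slope meets the entire second block.

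Now take $N$ blocks and give every pair of them its own plane. We call this a \emph{round}. A pick is compatible with later blocks with probability only $1/L$. However, the hyperedges have size about $Np$ and the optimum is about $Np/2$, so the factor $2$ is lost again.

\paragraph{Our construction.}
We double the optimum by running two rounds. The first is presented in $N/2$ copies. One copy is chosen at random, and the second round avoids that copy and meets all the others. We cannot afford new vertices for this, so the vertices that create the conflicts inside a round must also create those between rounds. Section~\ref{sec:design} provides a set system with this property. Each remaining conflict is between hyperedges in the same position among the $N$ blocks. Such conflicts involve only a $1/N$ fraction of the optimum, so we can pay for them with extra vertices.

\subsection{The set system}\label{sec:design}
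Let $N=2^n$ with $n\geq2$, and let $\F:=\F_N$. Fix a basis $u_1,\dots,u_n$ of $\F$ over $\F_2$. Write $\xi_1,\dots,\xi_n$ for the coordinates of $\xi\in\F$, and let $\langle\gamma,\xi\rangle:=\sum_i\gamma_i\xi_i\in\F_2$. Define $\F_2$-linear maps $A$ and $T_\gamma$ on $\F$, for $\gamma\in\F$, by
\[
(A\xi)_1=\xi_1,\quad(A\xi)_{i+1}=\xi_{i+1}+\xi_i,\qquad
(T_\gamma\xi)_1=0,\quad(T_\gamma\xi)_{i+1}=\gamma_i\xi_i\qquad(1\leq i<n).
\]
Note that $T_\gamma+T_{\gamma'}=T_{\gamma+\gamma'}$. The next lemma gives a linear system which is always nonsingular, but whose solution tells us whether $\gamma=0$.

\begin{lemma}\label{lem:or}
The map $A+T_\gamma$ is invertible for every $\gamma\in\F$. If $\gamma\neq0$, then $\langle\gamma,(A+T_\gamma)^{-1}u_1\rangle=1$.
\end{lemma}
\begin{proof}
The matrix of $A+T_\gamma$ is triangular with ones on the diagonal. The equation $(A+T_\gamma)\xi=u_1$ reads $\xi_1=1$ and $\xi_{i+1}=(1+\gamma_i)\xi_i$. So $\xi_i=1$ if and only if $\gamma_1=\dots=\gamma_{i-1}=0$. Hence $\gamma_i\xi_i=1$ exactly when $i$ is the first nonzero coordinate of $\gamma$.
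\end{proof}

Let $C\subseteq\F$ contain one element from each pair $\{c,c+1\}$, so that $|C|=N/2$. Let $\Omega$ be the set of tuples
\[
(x,\xi,\eta,\,y_0,y_1,y_2,\,z)\in(\F\setminus\{0\})\times\F^5\times\F_2,
\]
where we identify each tuple with the one obtained by adding $1$ to $y_0$ and $u_1$ to $y_1$. Every point of $\Omega$ has a well-defined \emph{base} $(x,\xi,\eta)$.

For $c\in C$, $\sigma\in\{0,1\}$, $a\in\F$ and $b=(b_1,b_2)\in\F^2$, let $S(c,\sigma,a,b)\subseteq\Omega$ consist of the points represented by a tuple with
\[
y_0=ax+c,\qquad y_1=T_c\xi+a\eta+b_1,\qquad y_2=a\cdot(A\xi)+a^2\eta+b_2,\qquad z=\langle c,\xi\rangle+\sigma.
\]
This set has exactly one point with each base, so its size is $(N-1)N^2$.

\begin{lemma}\label{lem:design}
Let $S=S(c,\sigma,a,b)$ and $S'=S(c',\sigma',a',b')$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Suppose that $c=c'$ and that $S\cap S'$ contains a point with base $(x,\xi,\eta)$. Then $\sigma=\sigma'$, and either $(a,b)=(a',b')$ or $a'=a+1/x$.
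\item Suppose that $a\neq a'$, and that $c\neq c'$ or $\sigma=\sigma'$. Then $S\cap S'\neq\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\alpha:=a+a'$, $\beta:=b+b'$ and $\gamma:=c+c'$. In characteristic two we have $a^2+a'^2=\alpha^2$. So $S$ and $S'$ have the same point with base $(x,\xi,\eta)$ if and only if some $\theta\in\F_2$ satisfies
\begin{align}
\alpha x+\gamma&=\theta,\label{eq:d0}\\
T_\gamma\xi+\alpha\eta&=\beta_1+\theta u_1,\label{eq:d1}\\
\alpha\cdot(A\xi)+\alpha^2\eta&=\beta_2,\label{eq:d2}\\
\langle\gamma,\xi\rangle&=\sigma+\sigma'.\label{eq:d3}
\end{align}

(i) Here $\gamma=0$, so~\eqref{eq:d3} gives $\sigma=\sigma'$. If $\theta=1$, then~\eqref{eq:d0} gives $\alpha=1/x$. If $\theta=0$, then $\alpha=0$ because $x\neq0$, and \eqref{eq:d1} and~\eqref{eq:d2} give $\beta=0$.

(ii) Since $\alpha\neq0$, equations \eqref{eq:d0}--\eqref{eq:d2} are equivalent to
\[
x=\frac{\gamma+\theta}{\alpha},\qquad(A+T_\gamma)\xi=\beta_1+\frac{\beta_2}{\alpha}+\theta u_1,\qquad\alpha\eta=A\xi+\frac{\beta_2}{\alpha}.
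\]
By Lemma~\ref{lem:or}, they have a unique solution $(x^\theta,\xi^\theta,\eta^\theta)\in\F^3$ for each $\theta$. It remains to choose $\theta$ so that~\eqref{eq:d3} holds and $x^\theta\neq0$.

If $c=c'$, then $\sigma=\sigma'$ by assumption and~\eqref{eq:d3} holds trivially. We take $\theta=1$, which gives $x^\theta=1/\alpha\neq0$.

If $c\neq c'$, then $\gamma\notin\{0,1\}$ by the choice of $C$, so both values $x^\theta$ are nonzero. Moreover, $\xi^0+\xi^1=(A+T_\gamma)^{-1}u_1$. By Lemma~\ref{lem:or}, the values $\langle\gamma,\xi^0\rangle$ and $\langle\gamma,\xi^1\rangle$ differ, so one of them equals $\sigma+\sigma'$.
\end{proof}

\subsection{Constructing the instance}
Besides $N$, the instance has three parameters: positive integers $L$ and $\ell$, and a prime $p\geq NL$. Let
\[
R:=N^2(p-1)/2,
\]
and let $q$ be a prime with $2R\leq q\leq4R$. We fix the following objects:
\begin{itemize}[itemsep=0pt]
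\item a linear order $\prec$ on $\F$;
\item a bijection $i\mapsto(b(i),j(i))$ from $[R]$ to $\F^2\times\{1,\dots,(p-1)/2\}$;
\item an injection $\tau:C\times[L]\to\F_p$;
\item injections of $C$ and of $[L]$ into $\F_q$, which let us use their elements as slopes. These exist because $q\geq p\geq NL$.
\end{itemize}

\paragraph{Arrival order.}
Hyperedges are indexed by tuples
\[
(c,\sigma,a,\lambda,i,\mu)\in C\times\{0,1\}\times\F\times[L]\times[R]\times\{0,1\}^\ell .
\]
Fixing an initial segment of the index defines four nested units:
\[
\text{a \emph{round} }(c,\sigma),\quad\text{a \emph{block} }(c,\sigma,a),\quad\text{a \emph{group} }(c,\sigma,a,\lambda),\quad\text{a \emph{phase} }(c,\sigma,a,\lambda,i).
\]
The adversary draws, uniformly and independently, a label $c^*\in C$, a label $\lambda^*\in[L]$ for every block, and a label $\mu^*\in\{0,1\}^\ell$ for every phase.

The \emph{first stage} consists of the rounds $(c,0)$ for all $c\in C$. The \emph{second stage} consists of the single round $(c^*,1)$. The hyperedges of each unit arrive consecutively. The blocks of a round arrive in the order $\prec$, and the phases of a group in increasing order of $i$. All other orders are arbitrary but fixed.

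\paragraph{The hyperedges.}
The vertex set contains a plane $\Pi_\omega$ of order $p$ for every $\omega\in\Omega$, a plane $\Pi_a$ of order $q$ for every $a\in\F$, and a plane $\Pi_B$ of order $q$ for every block $B$. These planes are pairwise disjoint. It also contains two \emph{switch vertices} $(G,\{i,i'\},s,0)$ and $(G,\{i,i'\},s,1)$ for every group $G$, all distinct $i,i'\in[R]$ and every $s\in[\ell]$. Finally, it contains one vertex for every phase.

The hyperedge $(c,\sigma,a,\lambda,i,\mu)$, with block $B$ and group $G$, is the union of five pieces.
\begin{enumerate}[label=(P\arabic*)]
\item\label{p:main} For every $\omega\in S(c,\sigma,a,b(i))$, one line of $\Pi_\omega$. Let $(x,\xi,\eta)$ be the base of $\omega$, and let $\tilde a:=a+1/x$.
\begin{itemize}[itemsep=0pt]
\item If $a\prec\tilde a$, the line has slope $\tau(c,\lambda)$ and intercept $j(i)$.
\item If $\tilde a\prec a$, the line has slope $\tau(c,\lambda^*(c,\sigma,\tilde a))$ and intercept $-j(i)$.
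\end{itemize}
\item\label{p:copy} The line of $\Pi_a$ with slope $c$ and intercept $\sigma R+i$.
\item\label{p:group} The line of $\Pi_B$ with slope $\lambda$ and intercept $i$.
\item\label{p:switch} For every $s\in[\ell]$, the switch vertices $(G,\{i,i'\},s,\mu_s)$ for $i'>i$, and $(G,\{i,i'\},s,1-\mu^*_s(G,i'))$ for $i'<i$.
\item\label{p:phase} The vertex of its phase.
\end{enumerate}

The definition makes the following property immediate.
\begin{equation}\label{eq:hidden}
\parbox{0.85\linewidth}{The label $\mu^*$ of a phase is independent of the input up to the end of that phase. The same holds for the label $\lambda^*$ of a block and the end of that block, and for $c^*$ and the end of the first stage.}
\end{equation}

\begin{lemma}\label{lem:size}
The vertices can be divided into at most $N^3p+(\ell+8)R$ parts, independently of the labels, so that every hyperedge has at most one vertex in each part.
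\end{lemma}
\begin{proof}
Classify a point of $\Pi_\omega$ by the base of $\omega$ and its own first coordinate. This gives $(N-1)N^2p$ parts. Classify the points of the planes $\Pi_a$ by their first coordinate, and separately do the same for the planes $\Pi_B$. This gives $2q\leq8R$ parts. Classify the switch vertices by $(i+i'\bmod R,\,s)$, which gives at most $\ell R$ parts. The phase vertices form one more part. The total is at most $N^3p+(\ell+8)R$, and each of \ref{p:main}--\ref{p:phase} uses every part at most once.
\end{proof}

\subsection{The intersection pattern}
We first show that a hyperedge with no correct label meets all later hyperedges. The lemma is stated in a more precise form, which is needed for free disposal.

\begin{lemma}\label{lem:conflict}
Let $e=(c,\sigma,a,\lambda,i,\mu)$ arrive before $e'=(c',\sigma',a',\lambda',i',\mu')$. If $e\cap e'=\emptyset$, then one of the following holds:
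\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $e$ is in the first stage, $e'$ is in the second stage, and $c=c^*$;
\item $e$ and $e'$ are in different blocks of one round, and $\lambda$ is the label $\lambda^*$ of the block of $e$;
\item $e$ and $e'$ are in different phases of one group, and $\mu$ is the label $\mu^*$ of the phase of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S:=S(c,\sigma,a,b(i))$ and $S':=S(c',\sigma',a',b(i'))$. We distinguish cases by the first coordinate in which the two indices differ.

\emph{Case $c\neq c'$.} If $a=a'$, then the lines~\ref{p:copy} intersect. If $a\neq a'$, then Lemma~\ref{lem:design}(ii) gives a point $\omega\in S\cap S'$. The two lines in $\Pi_\omega$ have slopes of the form $\tau(c,\cdot)$ and $\tau(c',\cdot)$. These are different, so the lines intersect. Hence this case cannot occur.

\emph{Case $\sigma\neq\sigma'$.} Then $e'$ is in the second stage and $c=c'=c^*$. This is (a).

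\emph{Case $a\neq a'$.} Then $a\prec a'$. By Lemma~\ref{lem:design}(ii) there is a point $\omega\in S\cap S'$, and by Lemma~\ref{lem:design}(i) its base satisfies $a'=a+1/x$. In $\Pi_\omega$, the line of $e$ therefore has slope $\tau(c,\lambda)$ and the line of $e'$ has slope $\tau(c,\lambda^*(c,\sigma,a))$. These lines are disjoint, so the slopes are equal. This is (b).

\emph{Case $\lambda\neq\lambda'$.} The lines~\ref{p:group} intersect, so this case cannot occur.

\emph{Case $i\neq i'$.} Then $i<i'$, and both hyperedges lie in one group $G$. For every $s$, the hyperedge $e$ contains $(G,\{i,i'\},s,\mu_s)$ and $e'$ contains $(G,\{i,i'\},s,1-\mu^*_s(G,i))$. These vertices are different, so $\mu=\mu^*(G,i)$. This is (c).

\emph{Case $\mu\neq\mu'$.} The hyperedges share the vertex~\ref{p:phase}, so this case cannot occur.
\end{proof}

Next, we show that the hyperedges with three correct labels form a matching.

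\begin{lemma}\label{lem:opt}
For every choice of the labels, the instance has a matching of size $N^3(p-1)$.
\end{lemma}
\begin{proof}
Take all hyperedges for which $c=c^*$, $\lambda$ is the label of the block, and $\mu$ is the label of the phase. There is one for each triple $(\sigma,a,i)$, so there are $2NR=N^3(p-1)$ of them. Consider two of them, with triples $(\sigma,a,i)\neq(\sigma',a',i')$.

Suppose that both use a plane $\Pi_\omega$. By Lemma~\ref{lem:design}(i), we have $\sigma=\sigma'$ and there are two possibilities.
\begin{itemize}[itemsep=0pt]
\item $(a,b(i))=(a',b(i'))$. The two lines have the same slope. Since $i\neq i'$, we have $j(i)\neq j(i')$, and the intercepts carry the same sign. So the lines are disjoint.
\item $a'=a+1/x$, say with $a\prec a'$. Both lines have slope $\tau(c^*,\lambda^*(c^*,\sigma,a))$. Their intercepts $j(i)$ and $-j(i')$ differ in $\F_p$, because $2\leq j(i)+j(i')\leq p-1$.
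\end{itemize}
If both use a plane $\Pi_a$, then their lines have slope $c^*$ and distinct intercepts in $\{1,\dots,2R\}$, and $2R\leq q$. If both use a plane $\Pi_B$, then their lines have slope $\lambda^*(B)$ and intercepts $i\neq i'$.

A common switch vertex would have the form $(G,\{i,i'\},s,\cdot)$, with both hyperedges in $G$ and, say, $i<i'$. But one hyperedge uses the last coordinate $\mu_s^*(G,i)$ and the other uses $1-\mu^*_s(G,i)$. Finally, the two hyperedges lie in different phases.
\end{proof}

\subsection{Bounding the value of an algorithm}
In the next two lemmas, the algorithm is deterministic and $\Match$ is its final matching. Expectations are taken over the labels.

\begin{lemma}\label{lem:irrev}
Suppose that $\delta:=2/N+1/L+2^{-\ell}<1$. Without free disposal, $\E|\Match|\leq1/(1-\delta)$.
\end{lemma}
\begin{proof}
Call a hyperedge \emph{lucky} if it is in the first stage and has $c=c^*$, or if its $\lambda$ is the label of its block, or if its $\mu$ is the label of its phase. By Lemma~\ref{lem:conflict}, all hyperedges of $\Match$ except the last one are lucky.

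Whether a hyperedge is accepted depends only on the input up to its arrival. By~\eqref{eq:hidden}, given this input it is lucky with probability at most $\delta$. Summing over all positions in the input gives $\E|\Match|\leq1+\delta\,\E|\Match|$.
\end{proof}

With free disposal, an algorithm can drop a wrong guess and try again. We account for this by adding up all of its attempts.

\begin{lemma}\label{lem:disposal}
With free disposal, $\E|\Match|\leq1+2/N+N^2/L+N^2LR\cdot2^{-\ell}$.
\end{lemma}
\begin{proof}
Say that the first stage is \emph{won} if, at its end, the algorithm holds a hyperedge with $c=c^*$. A block is won if, at its end, the algorithm holds one of its hyperedges with $\lambda=\lambda^*$. A phase is won if, at its end, the algorithm holds its hyperedge with $\mu=\mu^*$.

By Lemma~\ref{lem:conflict}, disjoint hyperedges of the first stage have the same $c$, disjoint hyperedges of a block have the same $\lambda$, and no two hyperedges of a phase are disjoint. So in each case the algorithm is committed to at most one value of the label. By~\eqref{eq:hidden}, the three winning probabilities are at most $2/N$, $1/L$ and $2^{-\ell}$. The input has $(N/2+1)N\leq N^2$ blocks and at most $N^2LR$ phases.

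Now list $\Match$ in order of arrival, and apply Lemma~\ref{lem:conflict} to each consecutive pair $e,e'$. The algorithm holds $e$ at all times after its arrival. So in cases (a), (b) and (c) it wins the first stage, the block of $e$ and the phase of $e$, respectively. Moreover, $e$ is the last hyperedge of $\Match$ in that stage, block or phase, so distinct pairs give distinct wins. Hence $|\Match|-1$ is at most the number of wins.
\end{proof}

\subsection{Putting everything together}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\zeta:=0.18$ for part (i) and $\zeta:=0.14$ for part (ii). Let $N$ be the largest power of two that is at most $k^\zeta$. Set $L:=N$ for part (i) and $L:=N^3$ for part (ii). In both parts, set $\ell:=\lceil3\log_2k\rceil$, and let $p$ be the largest prime that is at most
\[
x:=\frac{k-1}{N^3\big(1+(\ell+8)/N\big)}=\Theta(k^{1-3\zeta}).
\]
Theorem~\ref{thm:primes} gives $p\geq x(1-x^{-0.475})$. The condition $p\geq NL$ holds for large $k$. Indeed, in part (i) we have $p=\Theta(k^{0.46})$ and $NL\leq k^{0.36}$, while in part (ii) we have $p=\Theta(k^{0.58})$ and $NL\leq k^{0.56}$.

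Since $R\leq N^2p$, Lemma~\ref{lem:size} uses at most $k-1$ parts. We pad each hyperedge with private vertices so that it has exactly one vertex in each of $k$ parts, where the last part consists of private vertices only. This gives a $k$-partite instance under edge arrivals. Declaring the vertices of the last part to be online nodes gives an instance under vertex arrivals. In both cases we can fix the set of offline nodes in advance, independently of the labels. As $N^2L\leq k$ and $R\leq k$, there are at most $k^2$ phases and at most $2k^5$ hyperedges.

In both parts $0.475(1-3\zeta)>\zeta$. So Lemma~\ref{lem:opt} gives
\[
\opt(\Hyp)\geq N^3(p-1)\geq k\big(1-O(k^{-\zeta}\log k)\big).
\]
By Lemma~\ref{lem:irrev} in part (i), and by Lemma~\ref{lem:disposal} in part (ii), every deterministic algorithm satisfies $\E|\Match|\leq1+O(1/N)=1+O(k^{-\zeta})$. By Lemma~\ref{lem:yao}, the competitive ratio of every randomized algorithm is at most
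\[
\frac1{k-O(k^{1-\zeta}\log k)}.
\]
The theorem follows because $0.82<5/6$ and $0.86<7/8$.
\end{proof}

\section{Concluding remarks}\label{sec:conc}
We have shown that randomization improves on greedy by a factor of $1+k^{-\Theta(1)}$, but we have not determined the exponent. In additive terms, $k-1/\rho_k$ lies between $\Omega(1/\log k)$ and $k^{5/6}$. It would be interesting to know whether this quantity is unbounded. An algorithm showing this could not be analysed against the standard LP alone, because of its integrality gap.

The proof of Theorem~\ref{thm:lower} relies on the choice that an online node offers, and it does not cover edge arrivals. For $k=3$ it gives only a tiny improvement over $1/3$, while Theorem~\ref{thm:upper} says nothing for small $k$. The value of $\rho_3$ remains open.

\appendix
\section{Proof of Lemma~\ref{lem:yao}}\label{app:yao}
A $\rho$-competitive algorithm satisfies the stated inequality for every distribution. For a fixed distribution, the random choices of any algorithm can be fixed without lowering its expected value.

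For the converse, name all nodes by natural numbers, so that there are countably many instances. A deterministic algorithm assigns one of finitely many actions to every prefix of an instance, where an infeasible action is read as doing nothing. The deterministic algorithms therefore form a countable product $X$ of finite sets, which is compact and metrizable. For each $\Hyp$, the function $\val(\cdot,\Hyp)$ depends on finitely many coordinates, so it is continuous on $X$.

Let $Q_\Hyp$ be the set of probability measures on $X$ under which the expected value on $\Hyp$ is at least $\rho\,\opt(\Hyp)$. This set is weakly closed. For any finite family of instances, apply von Neumann's minimax theorem to the finite game with payoff $\val(\mathcal A,\Hyp)-\rho\,\opt(\Hyp)$. By assumption its value is nonnegative, so the corresponding sets $Q_\Hyp$ have a common element. The probability measures on $X$ form a weakly compact set, so all the sets $Q_\Hyp$ have a common element. This element is a $\rho$-competitive randomized algorithm. \qed

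\end{document}
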